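\documentclass[12pt]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newtheorem{memo}[thm]{Memo}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hd}{\mathcal{H}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\dv}{div}

\title{Calibrations for jump energies on partitions and eikonal fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the lower semicontinuity of energies concentrated on jump sets through a convex dual problem, whose optimizers are the candidates for calibrating a flat jump. For partitions, Ambrosio and Braides asked in 1990 whether lower semicontinuity (BV-ellipticity) forces the existence of such calibrations (biconvexity). We show that it does not, in any dimension $n\geq2$. Our example is explicit, it has the least possible number of phases, namely four, and its duality gap can be made arbitrarily large. For planar divergence-free unit vector fields with jump cost $|u^+-u^-|^p$ we show that there is no gap if $1\leq p\leq3$. This proves the lower semicontinuity conjectured by Ambrosio, De Lellis, and Mantegazza in 1999, which was known for $p=2$ and $p=3$.
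\end{abstract}

\noindent\textbf{Keywords}: biconvexity, BV-ellipticity, calibrations, convex duality, eikonal equation, line energies, lower semicontinuity, partitions

\tableofcontents

\section{Introduction}

The notion of \emph{BV-ellipticity} goes back to Ambrosio and Braides \cite{AB}. It requires a flat interface between two phases to be optimal for its own boundary values, and it characterizes the lower semicontinuous surface energies on partitions. Like quasiconvexity, it is hard to verify. The same authors gave a finite-dimensional sufficient condition, \emph{biconvexity}, and raised the question whether it is also necessary. This is a counterpart of Morrey's problem for surface energies, and it is the first subject of this article. The second is a conjecture of Ambrosio, De Lellis, and Mantegazza \cite{ADM} on the lower semicontinuity of line energies for the eikonal equation.

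Our view of biconvexity draws on the work of Lohmann, Schmitzer, and Wirth \cite{LSW} on multi-material transport. They extend a cost given on rank-one matrices to a \emph{generated norm}, which they describe through its dual constraint set, and they obtain calibrations as optimizers of the dual problem. They use this to prove that the mass defined by duality equals the mass defined by relaxation. A planar partition is a special multi-material flux: rotating the derivatives of the indicator functions of its $m$ phases gives a $1$-current with coefficients in $\R^m$. However, only finitely many multiplicities can occur, and the cost depends on the direction.

Both problems above concern the equality of dual and relaxed energy under a nonconvex constraint of this kind. We treat them by examining the dual problem for a single flat jump. For partitions, we make the dual constraints so rigid that their solutions form essentially one line. The potential of the remaining dual variable then yields a nonlinear lower bound which no calibration can provide. For eikonal fields, we solve the dual problem explicitly.

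The rest of this section contains the definitions, the earlier work, and the statements. Section~\ref{sec:prelim} collects notation and known facts, and Section~\ref{sec:dual} sets up the duality. Partitions are treated in Section~\ref{sec:part} and eikonal fields in Section~\ref{sec:eik}.

\subsection{Jump energies and calibrations}

Let $n\geq 2$, let $\Omega\subset\R^n$ be open, and let $K$ be a compact set of states.

\begin{defin}[Jump energy]
An \textbf{integrand} is a continuous function $f:K\times K\times\R^n\to[0,\infty)$ which is positively $1$-homogeneous in the last variable and satisfies $f(a,b,\nu)=f(b,a,-\nu)$ and $f(a,a,\nu)=0$. The \textbf{jump energy} of $u\in BV_{\mathrm{loc}}(\Omega;K)$ is
\[
E_f(u;\Omega)=\int_{J_u\cap\Omega}f(u^+,u^-,\nu_u)\dd\Hd^{n-1}.
\]
\end{defin}

We consider two models. Each has its admissible functions, its admissible jumps, and a vector space $\mathcal V$ of dual variables $V:K\to\R^n$.

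\begin{defin}[Two models]\leavevmode
\begin{itemize}
\item[(P)] \textbf{Partitions.} Here $K=\{1,\dots,m\}$. All $u\in BV_{\mathrm{loc}}(\Omega;K)$ and all jumps $(a,b,\nu)$ with $a\neq b$ and $|\nu|=1$ are admissible. The space $\mathcal V$ consists of all maps $K\to\R^n$.
\item[(E)] \textbf{Eikonal fields.} Here $n=2$ and $K=\mathcal S^1$. A field $u\in BV_{\mathrm{loc}}(\Omega;K)$ is admissible if $\dv u=0$. A jump $(a,b,\nu)$ with $a\neq b$ and $|\nu|=1$ is admissible if $(a-b)\cdot\nu=0$. The space $\mathcal V$ consists of the \textbf{entropies}
\[
V_\varphi(e^{\ii\theta})=\varphi(\theta)e^{\ii\theta}+\varphi'(\theta)\,\ii e^{\ii\theta},\qquad\varphi\in C^\infty(\R/2\pi\mathbb Z).
\]
\end{itemize}
\end{defin}

\begin{defin}[Dual problem and calibration]
The \textbf{dual constraint set} of $f$ is
\[
\mathcal C_f=\{V\in\mathcal V\mid (V(a)-V(b))\cdot\nu\leq f(a,b,\nu)\text{ for all admissible jumps }(a,b,\nu)\},
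\]
and the \textbf{dual problem} for a jump is
\begin{equation}\label{eq:D}\tag{$\mathcal D$}
f^{**}(a,b,\nu)=\sup_{V\in\mathcal C_f}(V(a)-V(b))\cdot\nu .
\end{equation}
A \textbf{calibration} of the jump is a maximizer with value $f(a,b,\nu)$. We call $f$ \textbf{calibrated} if every admissible jump has a calibration.
\end{defin}

In model (P), a \emph{flat partition} takes two values, one on each side of a hyperplane.

\begin{defin}[BV-ellipticity and biconvexity]
An integrand $f$ in model (P) is \textbf{BV-elliptic} if $E_f(u;\Omega)\geq E_f(u_0;\Omega)$ whenever $u_0$ is flat, $\Omega$ is bounded and open, and $\{u\neq u_0\}\Subset\Omega$. It is \textbf{biconvex} if
\[
f(i,j,\nu)=\Theta((\delta_i-\delta_j)\otimes\nu)
\]
for a convex and positively $1$-homogeneous $\Theta:\R^{m\times n}\to\R$, where $\delta_1,\dots,\delta_m$ is the standard basis of $\R^m$.
\end{defin}

\subsection{Earlier work on partitions and line energies}

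Biconvex integrands are BV-elliptic \cite{AB}. The version for a continuum of states is called \emph{joint convexity} \cite[Sec.~5.3]{AFP}. The underlying dual variables are the paired calibrations of Lawlor and Morgan \cite{LM}, which also define the convex relaxation in \cite{CCP}. Other sufficient conditions were studied by Morgan \cite{M} and Caraballo \cite{C09,C13}. The closest result on the converse that we know is due to Engl, Kreisbeck, and Morandotti \cite{EKM}. They proved that BV-ellipticity and biconvexity agree for vector-valued states if the integrand is a positively $1$-homogeneous function of the jump height $a-b$.

Two recent results on duality gaps are worth comparing with ours. Carioni and Patrini \cite{CP} showed that the crack-tip minimizer of the Mumford--Shah functional has no calibration. In our example the minimizer without calibration is a hyperplane. Gennaioli, Marinucci, Rindler, and Turnbull \cite{GMRT} showed that integral and normal filling norms in Euclidean space are equivalent. Our example rules out an analogous bound that is uniform over anisotropic partition energies.

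Line energies in model (E) were introduced by Aviles and Giga \cite{AG87}. The standard family is
\[
I_p(u;\Omega)=\int_{J_u\cap\Omega}|u^+-u^-|^p\dd\Hd^1,\qquad p>0 .
\]
It was shown in \cite{ADM} that $I_p$ is not lower semicontinuous for $p>3$, and lower semicontinuity was conjectured for $1\leq p\leq3$. The case $p=3$ rests on the entropies of Jin and Kohn \cite{JK}, see \cite{AG99,ADM}. General entropies were introduced in \cite{DKMO}. Ignat and Merlet \cite{IM} turned them into a criterion for lower semicontinuity and settled the case $p=2$. Bochard and Monteil \cite{BM} disproved lower semicontinuity for $0<p<1$. We know of no result for the remaining exponents.

\subsection{Main results}

We prove
\begin{itemize}
\item that BV-ellipticity implies biconvexity exactly when there are at most three phases,
\item that for four or more phases the two notions do not even agree up to a uniform factor, and
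\item that $I_p$ is calibrated, and hence lower semicontinuous, for all $1\leq p\leq3$.
\end{itemize}

\begin{thm}[BV-ellipticity and biconvexity]\label{thm:P}
Consider model (P) in dimension $n\geq2$.
\begin{enumerate}
\item[(i)] If $m\leq3$, then every BV-elliptic integrand is biconvex.
\item[(ii)] If $m\geq4$ and $\tau>0$, then there is a BV-elliptic integrand $f$ such that every biconvex $g\leq f$ satisfies
\[
g(1,2,e_2)\leq\tau f(1,2,e_2).
\]
For $i\neq j$, the functions $f(i,j,\cdot)$ can be chosen as uniformly convex norms that are smooth away from the origin. The energy $E_f$ is lower semicontinuous in $L^1$.
\end{enumerate}
\end{thm}

Part (i) is elementary and close to \cite{C09}. We include it to show that part (ii) is sharp.

The planar example is easy to write down. Attach to the four phases the corners of the unit square,
\[
P_1=(0,0),\qquad P_2=(1,0),\qquad P_3=(0,1),\qquad P_4=(1,1),
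\]
and set
\begin{equation}\label{eq:f0}
f_0(i,j,\nu)=\begin{cases}\max\{|\nu_1|,|\nu_2|\}&\text{if }\{i,j\}=\{1,2\},\\ |(P_i-P_j)\cdot\nu|&\text{else.}\end{cases}
\end{equation}
Adding $\varepsilon|\nu|$ for $i\neq j$ gives a BV-elliptic integrand for every $\varepsilon\geq0$, and this integrand is not biconvex if $\varepsilon\leq1/5$.

Here is why the horizontal interface between phases $1$ and $2$ is optimal. For a cheap competitor $u$, the field $P_u$ is almost divergence-free, so it has an approximate potential $\psi$. Regard the horizontal variable as time and follow the spatial minimum of $\psi$. Up to errors controlled by the energy, this minimum decreases with speed at least $1/2$ unless it lies on an interface between phases $1$ and $2$. The boundary values force it to return to its initial height. Following a minimum in this way is the usual comparison argument for Hamilton--Jacobi equations.

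We now turn to model (E).

\begin{thm}[Calibrations for power costs]\label{thm:E}
Let $1\leq p\leq3$. In model (E), the integrand $|a-b|^p|\nu|$ is calibrated. Consequently, if $u_h$ and $u$ are admissible and $u_h\to u$ in $L^1_{\mathrm{loc}}(\Omega)$, then
\[
I_p(u;\Omega)\leq\liminf_{h\to\infty}I_p(u_h;\Omega).
\]
\end{thm}

No uniform $BV$ bound on the sequence is assumed. Each calibration is a combination of two consecutive Fourier modes, with weights determined by the first order optimality condition for \eqref{eq:D}. Together with the counterexamples in \cite{ADM,BM}, Theorem~\ref{thm:E} decides all exponents.

\begin{coro}[Lower semicontinuous power costs]
For $p>0$, the energy $I_p$ is lower semicontinuous on admissible fields in every planar domain if and only if $1\leq p\leq3$.
\end{coro}

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic notation}

\begin{itemize}
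\item $m,n$: \textbf{number of phases} and \textbf{spatial dimension}
\item $e_1,\dots,e_n$: \textbf{standard basis} of $\R^n$; we identify $\R^2$ with $\mathbb C$
\item $J_u,u^\pm,\nu_u$: \textbf{jump set}, \textbf{traces}, and \textbf{unit normal} of $u\in BV_{\mathrm{loc}}$, with $\nu_u$ pointing to the side of $u^+$
\item $\widetilde Du$: \textbf{diffuse part} of the derivative $Du$
\item $Q_R$: the \textbf{cube} $(-R,R)^n$
\item $V_i$: the value $V(i)$ in model (P); we view $V$ as the \textbf{matrix} with rows $V_i$
\item $V:M$: \textbf{Frobenius product} of matrices
\end{itemize}
A partition is \emph{polyhedral} (\emph{polygonal} if $n=2$) if its jump set is locally a finite union of $(n-1)$-simplices, up to an $\Hd^{n-1}$-null set.

\subsection{Classical statements}

\begin{prop}[{Ellipticity and semicontinuity, \cite{AB}, see also \cite[Ch.~5]{AFP}}]\label{prop:AB}
Let $f$ be a BV-elliptic integrand in model (P). Then each $f(i,j,\cdot)$ is convex, and $f(i,j,\nu)\leq f(i,l,\nu)+f(l,j,\nu)$ for all $i,j,l,\nu$. If the functions $f(i,j,\cdot)$ with $i\neq j$ are norms, then $E_f(\cdot\,;\Omega)$ is lower semicontinuous in $L^1$ on $BV(\Omega;K)$ for every bounded open $\Omega$.
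\end{prop}

\begin{prop}[Polyhedral approximation, \cite{BCG}]\label{prop:BCG}
Let $f$ be an integrand in model (P) and let $u\in BV(Q_R;K)$. There are polyhedral partitions $u_h\to u$ in $L^1(Q_R)$ with $E_f(u_h;Q_R)\to E_f(u;Q_R)$.
\end{prop}

\begin{memo}[Chain rule]\label{memo:chain}
In both models, the jumps of an admissible $u$ are admissible $\Hd^{n-1}$-a.e., and
\begin{equation}\label{eq:chain}
\dv V(u)=(V(u^+)-V(u^-))\cdot\nu_u\ \Hd^{n-1}\llcorner J_u\qquad\text{for all }V\in\mathcal V .
\end{equation}
For partitions this is clear. In model (E), the jump part of $\dv u=0$ gives $(u^+-u^-)\cdot\nu_u=0$. The chain rule in $BV$ \cite[Thm.~3.96]{AFP}, applied to $|u|^2=1$, shows that $\widetilde Du=\ii u\otimes\xi$ for a vector measure $\xi$, where $u$ denotes the approximate limit. The diffuse part of $\dv u=0$ then reads $\ii u\cdot\xi=0$. Since
\[
\tfrac{\mathrm d}{\mathrm d\theta}V_\varphi(e^{\ii\theta})=(\varphi+\varphi'')(\theta)\,\ii e^{\ii\theta},
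\]
the same chain rule shows that the diffuse part of $\dv V_\varphi(u)$ is $(\varphi+\varphi'')\,\ii u\cdot\xi=0$.
\end{memo}

\section{Duality for jump energies}\label{sec:dual}

The first statement in this section resembles the dual description of the mass in \cite{LSW}, and the second adapts that of the generated norm. That calibrations give lower semicontinuity is known in both models \cite{AB,IM}. We include the short proof.

\subsection{Dual representation of $E_f$}

\begin{prop}[Energy as a supremum]\label{prop:sup}
Let $f$ be calibrated. Then every admissible $u$ satisfies
\begin{equation}\label{eq:sup}
E_f(u;\Omega)=\sup\Big\{-\sum_l\int_\Omega\nabla\chi_l\cdot V^l(u)\dd x\Big\},
\end{equation}
where the supremum is over finitely many $V^l\in\mathcal C_f$ and $\chi_l\in C_c^\infty(\Omega;[0,1])$ with disjoint supports. In particular, $E_f$ is lower semicontinuous in $L^1_{\mathrm{loc}}$ on admissible functions. In model (P), $f$ is BV-elliptic.
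\end{prop}

\begin{proof}
The inequality ``$\geq$'' follows from \eqref{eq:chain}. For the converse, take a sequence $V^1=0,V^2,\dots$ which is dense in $\mathcal C_f$ for the uniform norm, and put
\[
w_l=(V^l(u^+)-V^l(u^-))\cdot\nu_u .
\]
Since $f$ is calibrated, $\sup_lw_l=f(u^+,u^-,\nu_u)$ a.e.\ on $J_u$. By monotone convergence, $\int_{J_u}\max_{l\leq L}w_l\dd\Hd^{n-1}$ tends to $E_f(u;\Omega)$ as $L\to\infty$.

Fix $L$ and split $J_u$ into Borel sets $B_l$ on which $w_l$ attains this maximum. By inner regularity, the integral is the supremum of $\sum_l(\dv V^l(u))(C_l)$ over compact sets $C_l\subset B_l$. Choose $\chi_l=1$ on $C_l$ with disjoint supports shrinking to $C_l$. As $\dv V^l(u)$ is a Radon measure, this proves ``$\leq$''.

Every expression in the supremum \eqref{eq:sup} is continuous in $L^1_{\mathrm{loc}}$, which gives lower semicontinuity. Finally, let $V$ calibrate the jump of a flat partition $u_0$, and let $\{u\neq u_0\}\Subset\Omega$. Then
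\[
E_f(u;\Omega)\geq(\dv V(u))(\Omega)=(\dv V(u_0))(\Omega)=E_f(u_0;\Omega).\qedhere
\]
\end{proof}

\subsection{Biconvexity via the generated norm}

\begin{prop}[Dual value as envelope]\label{prop:env}
In model (P), the supremum in \eqref{eq:D} is attained, and $f^{**}$ is the largest biconvex integrand below $f$. In particular, $f$ is biconvex if and only if it is calibrated.
\end{prop}

\begin{proof}
Adding the same vector to all $V_i$ changes neither the constraints nor the objective in \eqref{eq:D}. We may therefore restrict to the compact set $\mathcal C=\mathcal C_f\cap\{V_m=0\}$, on which the maximum is attained. The support function $H(M)=\max_{V\in\mathcal C}V:M$ is convex and positively $1$-homogeneous, and
\[
f^{**}(i,j,\nu)=H((\delta_i-\delta_j)\otimes\nu)\leq f(i,j,\nu).
\]
Now let $g\leq f$ be biconvex with associated function $\Theta$. Every $V\in\partial\Theta(0)$ satisfies $(V_i-V_j)\cdot\nu\leq g(i,j,\nu)$, so $\partial\Theta(0)\subset\mathcal C_f$. Since $\Theta$ is the support function of $\partial\Theta(0)$, we get $g\leq f^{**}$.
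\end{proof}

\section{BV-elliptic integrands without calibrations}\label{sec:part}

We first study the planar integrand \eqref{eq:f0}. Higher dimensions and further phases are added in Section~\ref{sec:proofP}.

\subsection{Upper bound for $f^{**}$ via the dual constraints}

Let $\Gamma=\{13,14,23,24,34\}$ be the set of pairs other than $12$, and define
\[
\eta_{13}=(1,0),\quad\eta_{14}=(-1,1),\quad\eta_{23}=(-1,-1),\quad\eta_{24}=(1,0),\quad\eta_{34}=(0,-1).
\]
For $n>2$ we extend these vectors by zeros. Each $\eta_{ij}$ is orthogonal to $P_i-P_j$, so
\begin{equation}\label{eq:free}
f_0(i,j,\eta_{ij})=0\quad\text{for }ij\in\Gamma,\qquad\text{while}\qquad\sum_{ij\in\Gamma}|\eta_{ij}|=3+2\sqrt2 .
\end{equation}

\begin{lem}[Five constraints control the sixth pair]\label{lem:five}
Every integrand $f$ with $m\geq4$ satisfies
\[
f^{**}(1,2,e_2)\leq\sum_{ij\in\Gamma}f(i,j,\eta_{ij}).
\]
\end{lem}

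\begin{proof}
We have
\[
\eta_{13}+\eta_{14}=e_2,\quad\eta_{23}+\eta_{24}=-e_2,\quad\eta_{34}-\eta_{13}-\eta_{23}=0,\quad\eta_{14}+\eta_{24}+\eta_{34}=0 .
\]
Hence $(V_1-V_2)\cdot e_2=\sum_{ij\in\Gamma}(V_i-V_j)\cdot\eta_{ij}$ for every $V$. If $V\in\mathcal C_f$, each summand is at most $f(i,j,\eta_{ij})$.
\end{proof}

In particular, $f_0^{**}(1,2,e_2)=0$, although $f_0(1,2,e_2)=1$.

\subsection{Lower bound for $E_{f_0}$ via the minimum of a potential}

Write $(t,y)$ for the coordinates in $\R^2$ and $P_i=(\sigma_i,\rho_i)$. We use two properties of $f_0$:
\begin{equation}\label{eq:two}
f_0(i,j,\nu)\geq|(P_i-P_j)\cdot\nu|\quad\text{for all }i,j,\qquad f_0(2,1,\nu)\geq|\nu_2| .
\end{equation}

\begin{prop}[Minimum principle]\label{prop:min}
Let $S=(-T,T)\times(-R,R)$, and let $\ell:[-T,T]\to(-R,R)$ be affine. Let $u_0=1$ below the graph of $\ell$ and $u_0=2$ above it. Then every polygonal partition $u$ with $\{u\neq u_0\}\Subset S$ satisfies
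\[
E_{f_0}(u;S)\geq2T .
\]
\end{prop}

\begin{proof}
STEP 1 (The potential). Write $(\sigma,\rho)=P_u$ and define
\[
\psi(t,y)=\frac12\int_{-R}^y\Big(\sigma(t,z)-\frac12\Big)\dd z-\frac12\int_y^R\Big(\sigma(t,z)-\frac12\Big)\dd z,\qquad\omega(t)=\min_{|y|\leq R}\psi(t,y).
\]
Then $\partial_y\psi=\sigma-\frac12\in\{\pm\frac12\}$. This slope is negative near $y=-R$ and positive near $y=R$. Hence the minimum is attained at an interior point where $\sigma$ jumps from $0$ below to $1$ above. For $|t|$ close to $T$ we have $u=u_0$, and thus
\begin{equation}\label{eq:ends}
\omega(t)=\psi(t,\ell(t))=-R/2 .
\end{equation}

STEP 2 (Evolution of the minimum). After removing finitely many exceptional times, we obtain open intervals over each of which the jump set consists of affine graphs $y_1(t)<\dots<y_L(t)$, with $u$ constant between consecutive graphs. Fix such an interval. Mark the values above and below the $l$-th graph by $+$ and $-$, and set
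\[
D_l=(P_{u_l^+}-P_{u_l^-})\cdot(-y_l',1)=(\rho_l^+-\rho_l^-)-(\sigma_l^+-\sigma_l^-)y_l' .
\]
Since $\rho=0$ near $y=\pm R$, telescoping gives, away from the graphs,
\begin{align*}
\partial_t\int_{-R}^y\sigma\dd z&=-\sum_{y_l<y}(\sigma_l^+-\sigma_l^-)y_l'=\sum_{y_l<y}D_l-\rho(t,y),\\
\partial_t\int_y^R\sigma\dd z&=-\sum_{y_l>y}(\sigma_l^+-\sigma_l^-)y_l'=\sum_{y_l>y}D_l+\rho(t,y).
\end{align*}
Therefore
\begin{equation}\label{eq:HJ}
\partial_t\psi=-\rho+\frac12\sum_{y_l<y}D_l-\frac12\sum_{y_l>y}D_l .
\end{equation}

Let $r$ be an index with $\sigma_r^-=0$ and $\sigma_r^+=1$. The function $\psi$ is continuous across the $r$-th graph, so the derivative of $\psi(t,y_r(t))$ can be computed from either side. Add the two results. The terms $y_r'\,\partial_y\psi$ cancel because the slopes are $\pm\frac12$, and the terms $\pm\frac12D_r$ from \eqref{eq:HJ} cancel as well. We obtain
\begin{equation}\label{eq:corner}
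2\frac{\mathrm d}{\mathrm dt}\psi(t,y_r(t))=-(\rho_r^++\rho_r^-)+\sum_{l<r}D_l-\sum_{l>r}D_l .
\end{equation}
On our interval, $\omega$ is the minimum of these finitely many affine functions of $t$. It is therefore Lipschitz, and for all but finitely many $t$ the number $2\omega'(t)$ is given by \eqref{eq:corner} with a minimizing index $r$.

STEP 3 (Energy per unit time). The energy over the interval is the integral of
\[
e(t)=\sum_lf_0\big(u_l^+,u_l^-,(-y_l',1)\big).
\]
By \eqref{eq:two}, the $l$-th summand is at least $|D_l|$. Using this for $l\neq r$, together with \eqref{eq:corner}, we find
\[
e(t)\geq2\omega'(t)+(\rho_r^++\rho_r^-)+f_0\big(u_r^+,u_r^-,(-y_r',1)\big).
\]
Either $\rho_r^++\rho_r^-\geq1$, or $u_r^-=1$ and $u_r^+=2$. In the second case the last term is at least $1$ by \eqref{eq:two}. In both cases,
\begin{equation}\label{eq:rate}
e(t)\geq2\omega'(t)+1 .
\end{equation}

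STEP 4 (Exceptional times). At an exceptional time $t$, the function $\psi$ has one-sided limits in $t$, uniformly in $y$. By its definition,
\[
2|\omega(t+)-\omega(t-)|\leq\int_{-R}^R|\sigma(t+,z)-\sigma(t-,z)|\dd z .
\]
Since $f_0(i,j,e_1)\geq|\sigma_i-\sigma_j|$, the right-hand side is at most the energy of the edges contained in $\{t\}\times(-R,R)$.

FINAL STEP. Integrate \eqref{eq:rate} over all intervals and add the estimates from Step 4. By \eqref{eq:ends}, the increments and jumps of $\omega$ sum to zero. Hence $E_{f_0}(u;S)\geq2T$.
\end{proof}

For $n>2$ we let $f_0(i,j,\nu)$ depend only on $\nu'=(\nu_1,\nu_2)$.

\begin{coro}[Ellipticity of $f_0$]\label{cor:ell}
The integrand $f_0$ is BV-elliptic in every dimension $n\geq2$.
\end{coro}

\begin{proof}
Let $u_0$ be flat and let $u=u_0$ outside a compact set. The difference
\[
\Delta(u)=E_{f_0}(u;\Omega)-E_{f_0}(u_0;\Omega)
\]
is the same for all bounded open $\Omega$ containing this set. We have to show $\Delta(u)\geq0$.

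\underline{$n=2$ and $u$ polygonal:} The integrand $g_0(i,j,\nu)=|(P_i-P_j)\cdot\nu|$ is calibrated by $\pm P$. By Proposition~\ref{prop:sup},
\begin{equation}\label{eq:linear}
E_{f_0}(u;\Omega)\geq E_{g_0}(u;\Omega)\geq E_{g_0}(u_0;\Omega).
\end{equation}
This proves the claim unless $u_0$ has the phases $1$ and $2$ and its normal satisfies $\nu_2\neq0$. In that case the interface is the graph of an affine function $\ell$. Since $f_0$ is even in $\nu$, the reflection $x\mapsto-x$ allows us to assume that phase $1$ lies below. Take a sufficiently large rectangle $S$ as in Proposition~\ref{prop:min}. That proposition and \eqref{eq:linear} give
\[
E_{f_0}(u;S)\geq2T\max\{1,|\ell'|\}=E_{f_0}(u_0;S).
\]

\underline{$n>2$ and $u$ polyhedral:} On a face with unit normal $\nu$, the projection onto the last $n-2$ coordinates has coarea factor $|\nu'|$. Hence
\[
E_{f_0}(u;Q_R)=\int_{(-R,R)^{n-2}}E_{f_0}\big(u(\cdot,z);(-R,R)^2\big)\dd z,
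\]
and likewise for $u_0$. If the normal of $u_0$ has $\nu'=0$, then $u_0$ has zero energy. Otherwise its slices are flat, and the planar case applies for a.e.\ $z$.

\underline{General $u$:} Let $\{u\neq u_0\}\Subset Q_R$ and $R'>R$. Let $u_h$ approximate $u$ on $Q_{R'}$ as in Proposition~\ref{prop:BCG}. By Fubini's theorem, there are a subsequence and $r\in(R,R')$ such that $\partial Q_r$ meets all jump sets in $\Hd^{n-1}$-null sets and
\[
\Hd^{n-1}(\partial Q_r\cap\{u_h\neq u_0\})\to0 .
\]
Let $\tilde u_h$ be the polyhedral partition equal to $u_h$ in $Q_r$ and to $u_0$ outside. Then
\[
0\leq\limsup_h\Delta(\tilde u_h)\leq\Delta(u)+E_{f_0}(u_0;Q_{R'}\setminus\overline{Q_R}).
\]
The last term tends to zero as $R'\downarrow R$.
\end{proof}

\subsection{The threshold of four phases}\label{sec:proofP}

\begin{proof}[Proof of Theorem~\ref{thm:P}]
\underline{Part (i):} By Proposition~\ref{prop:AB}, $f(i,j,\cdot)$ is the support function of a compact convex set $W_{ij}=-W_{ji}$. After relabelling, it suffices to calibrate a jump $(1,2,\nu)$. Pick $w\in W_{12}$ with $w\cdot\nu=f(1,2,\nu)$, and set $V_1=w$ and $V_2=0$. If $m=3$, the triangle inequality gives $W_{12}\subset W_{13}+W_{32}$. We may thus choose $V_3\in W_{32}$ with $w-V_3\in W_{13}$. Then $V$ is a calibration, and Proposition~\ref{prop:env} applies.

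\underline{Part (ii):} Put $\pi(i)=\min\{i,4\}$, and for $i\neq j$ and $\varepsilon>0$ define
\[
f_\varepsilon(i,j,\nu)=f_0(\pi(i),\pi(j),\nu)+\varepsilon|\nu| .
\]
The first summand is BV-elliptic, by Corollary~\ref{cor:ell} applied to $\pi\circ u$. The second is BV-elliptic because the jump $(i,j,\nu)$ is calibrated by $V_i=\varepsilon\nu$ and $V_l=0$ for $l\neq i$. Thus $f_\varepsilon$ is BV-elliptic. Lemma~\ref{lem:five} and \eqref{eq:free} give
\begin{equation}\label{eq:gap}
f_\varepsilon^{**}(1,2,e_2)\leq\sum_{ij\in\Gamma}f_\varepsilon(i,j,\eta_{ij})=(3+2\sqrt2)\varepsilon,\qquad f_\varepsilon(1,2,e_2)=1+\varepsilon .
\end{equation}

To obtain smooth norms, fix $\varepsilon=\tau/6$. Take a smooth probability density $\zeta$ with respect to Haar measure on $\mathrm{SO}(n)$, and set
\[
f(i,j,\nu)=\int_{\mathrm{SO}(n)}f_\varepsilon(i,j,O\nu)\,\zeta(O)\dd O .
\]
Rotations and averages preserve BV-ellipticity. For $i\neq j$, the function $f(i,j,\cdot)$ is smooth away from the origin and is the sum of a seminorm and $\varepsilon|\cdot|$. It is therefore a uniformly convex norm. As the support of $\zeta$ shrinks to the identity, $f$ converges locally uniformly to $f_\varepsilon$. By \eqref{eq:gap} and Lemma~\ref{lem:five}, we then have $f^{**}(1,2,e_2)\leq\tau f(1,2,e_2)$. The claims follow from Propositions~\ref{prop:env} and~\ref{prop:AB}.
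\end{proof}

\begin{rem}[A continuum of states]
The failure is not caused by the finiteness of $K$. For $a\in[1,4]$ and $|s|<1/4$, let $\pi_s(a)$ be the integer nearest to $a+s$, with ties rounded up. Set
\[
F(a,b,\nu)=2\int_{-1/4}^{1/4}f_\varepsilon(\pi_s(a),\pi_s(b),\nu)\dd s .
\]
This integrand is continuous. Applying the ellipticity of $f_\varepsilon$ to $\pi_s\circ u$ shows that flat jumps minimize $E_F$ among all $BV$ competitors with finite range. On integer states, $F$ equals $f_\varepsilon$. By \eqref{eq:gap}, for $\varepsilon\leq1/5$ the integrand $F$ is not a supremum of functions $(V(a)-V(b))\cdot\nu$. In other words, it is not jointly convex.
\end{rem}

\section{Calibrations for line energies}\label{sec:eik}

\subsection{The dual constraint for Fourier modes}

Up to exchanging the two states, every admissible jump in model (E) has the form
\begin{equation}\label{eq:jump}
a=e^{\ii(\alpha+\beta)},\qquad b=e^{\ii(\alpha-\beta)},\qquad\nu=\pm e^{\ii\alpha},\qquad0<\beta\leq\pi/2 ,
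\end{equation}
and then $|a-b|=2\sin\beta$. For integers $k\geq2$ define
\[
q_k(\beta)=\cot\beta\,\sin k\beta-k\cos k\beta .
\]
For instance, $q_2=2\sin^2\beta$, which corresponds to the entropies of \cite{JK}.

\begin{lem}[Jump of a Fourier entropy]\label{lem:mode}
Let $\varphi(\theta)=\sin k(\theta-\alpha_0)$. For the jump \eqref{eq:jump} we have
\[
(V_\varphi(a)-V_\varphi(b))\cdot e^{\ii\alpha}=2\sin\beta\;q_k(\beta)\cos k(\alpha-\alpha_0).
\]
\end{lem}

\begin{proof}
By the definition of $V_\varphi$, the left-hand side equals
\[
\cos\beta\,\big[\varphi(\alpha+\beta)-\varphi(\alpha-\beta)\big]-\sin\beta\,\big[\varphi'(\alpha+\beta)+\varphi'(\alpha-\beta)\big].
\]
The two brackets are $2\sin k\beta\,\cos k(\alpha-\alpha_0)$ and $2k\cos k\beta\,\cos k(\alpha-\alpha_0)$, respectively.
\end{proof}

\subsection{Dual optimizers via two consecutive modes}

The following inequality is the core of Theorem~\ref{thm:E}. Step 4 of its proof is modelled on the classical Sonine argument for the successive maxima of an oscillating function \cite[Sec.~7.31]{Sz}.

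\begin{prop}[Touching a power from below]\label{prop:touch}
Let $0\leq\gamma\leq2$ and $0<\beta_0\leq\pi/2$. There are $k\geq2$ and $\lambda,\mu\geq0$ such that
\begin{align}
\lambda|q_k(\beta)|+\mu|q_{k+1}(\beta)|&\leq\sin^\gamma\beta\qquad\text{for all }0<\beta\leq\pi/2,\label{eq:below}\\
\lambda q_k(\beta_0)+\mu q_{k+1}(\beta_0)&=\sin^\gamma\beta_0 .\label{eq:touch}
\end{align}
\end{prop}

\begin{proof}
For $\beta_0=\pi/2$ take $k=2$, $\lambda=1/2$, and $\mu=0$. From now on let $\beta_0<\pi/2$. We abbreviate $s=\sin\beta$, $c=\cos\beta$, and $\kappa=\cot\beta$.

STEP 1 (Signs). The function $sq_k=c\sin k\beta-ks\cos k\beta$ vanishes at $0$, and
\begin{equation}\label{eq:der}
(sq_k)'=(k^2-1)\,s\sin k\beta .
\end{equation}
Hence $sq_k$ increases on $(0,\pi/k)$. Likewise, $sq_{k+1}$ increases on $(0,\pi/(k+1))$ and decreases on $(\pi/(k+1),\pi/k)$. At the right endpoint we have $q_{k+1}(\pi/k)=k\cos(\pi/k)\geq0$. Therefore
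\begin{equation}\label{eq:pos}
q_k>0\quad\text{and}\quad q_{k+1}>0\qquad\text{on }(0,\pi/k).
\end{equation}

STEP 2 (Choice of modes and weights). Put $v_k=q_k/s^\gamma$, and let $j\geq2$ satisfy $\pi/(j+1)\leq\beta_0<\pi/j$. The function $v_2=2s^{2-\gamma}$ is nondecreasing. On $[\pi/(j+1),\pi/j]$, the function $v_{j+1}=sq_{j+1}/s^{1+\gamma}$ is nonincreasing by Step 1. Thus $v_2'(\beta_0)\geq0\geq v_{j+1}'(\beta_0)$, and there is $k\in\{2,\dots,j\}$ with
\[
v_k'(\beta_0)\geq0\geq v_{k+1}'(\beta_0).
\]
Note that $\beta_0<\pi/k$. Choose $\lambda,\mu\geq0$, not both zero, such that $\beta_0$ is a critical point of
\[
v=\lambda v_k+\mu v_{k+1}.
\]
By \eqref{eq:pos}, $v$ is positive on $(0,\pi/k)$. We rescale so that $v(\beta_0)=1$, which is \eqref{eq:touch}.

STEP 3 (Inequality \eqref{eq:below} for $\beta\leq\pi/k$). Let $U$ be the real polynomial with
\[
U(\cos\beta)=\frac{\lambda\sin k\beta+\mu\sin(k+1)\beta}{\sin\beta}.
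\]
All its zeros are real. Indeed, if $\mu=0$, then $U$ has degree $k-1$ and vanishes at $\cos(l\pi/k)$ for $l=1,\dots,k-1$. If $\mu>0$, then $U$ has degree $k$, it takes the values $(-1)^l\mu$ at these points, and $U(1)>0$. So it has at least $k-1$ real zeros, and the remaining zero must be real too. By Rolle's theorem, $U'$ has no nonreal zeros either. Hence $\log|U'|$ is concave on every interval on which $U'\neq0$.

Differentiating the definition of $U$ gives $\lambda q_k+\mu q_{k+1}=s^2U'(c)$. Thus
\[
\log v=(1-\gamma/2)\log(1-c^2)+\log U'(c)
\]
is a concave function of $c\in(\cos(\pi/k),1)$. It has a critical point at $\cos\beta_0$, so $v\leq1$ on $(0,\pi/k)$. By \eqref{eq:pos} and continuity, \eqref{eq:below} holds on $(0,\pi/k]$.

STEP 4 (A decreasing envelope). We have $q_k=\operatorname{Re}Z_k$ for $Z_k=-(k+\ii\kappa)e^{\ii k\beta}$, and
\[
\operatorname{Re}(\overline{Z_k}Z_{k+1})=\operatorname{Re}\big[(k^2+k+\kappa^2-\ii\kappa)e^{\ii\beta}\big]=(k^2+k+1+\kappa^2)\,c .
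\]
It follows that
\[
|\lambda Z_k\pm\mu Z_{k+1}|^2=\lambda^2(k^2+\kappa^2)+\mu^2((k+1)^2+\kappa^2)\pm2\lambda\mu(k^2+k+1+\kappa^2)\,c .
\]
On $(0,\pi/2]$, both $\kappa$ and $c$ are nonnegative and decreasing. Hence $Z=\lambda Z_k+\mu Z_{k+1}$ has nonincreasing modulus there, and
\begin{equation}\label{eq:envelope}
\lambda|q_k|+\mu|q_{k+1}|=\max_\pm|\operatorname{Re}(\lambda Z_k\pm\mu Z_{k+1})|\leq|Z| .
\end{equation}

FINAL STEP. Since $\operatorname{Im}Z_k=-k\sin k\beta-\kappa\cos k\beta$, we have $\operatorname{Im}Z\to-\infty$ as $\beta\downarrow0$. At $\beta=\pi/k$ we have
\[
\operatorname{Im}Z_k=\kappa\geq0\qquad\text{and}\qquad\operatorname{Im}Z_{k+1}=(k+1)s+\kappa c>0 .
\]
So $Z(\beta_*)$ is real for some $\beta_*\in(0,\pi/k]$, and Step 3 gives $|Z(\beta_*)|\leq\sin^\gamma\beta_*$. For $\pi/k\leq\beta\leq\pi/2$, we conclude from \eqref{eq:envelope} that
\[
\lambda|q_k(\beta)|+\mu|q_{k+1}(\beta)|\leq|Z(\beta)|\leq|Z(\beta_*)|\leq\sin^\gamma\beta_*\leq\sin^\gamma\beta .\qedhere
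\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:E}]
Let $f(a,b,\nu)=|a-b|^p|\nu|$, and fix an admissible jump with parameters $\alpha_0,\beta_0$ as in \eqref{eq:jump}. Apply Proposition~\ref{prop:touch} with $\gamma=p-1$, and set
\[
\varphi(\theta)=2^{p-1}\big(\lambda\sin k(\theta-\alpha_0)+\mu\sin(k+1)(\theta-\alpha_0)\big).
\]
By Lemma~\ref{lem:mode} and \eqref{eq:below}, every admissible jump satisfies
\[
|(V_\varphi(a)-V_\varphi(b))\cdot\nu|\leq2^p\sin\beta\,\big(\lambda|q_k(\beta)|+\mu|q_{k+1}(\beta)|\big)\leq(2\sin\beta)^p=|a-b|^p .
\]
Thus $\pm V_\varphi\in\mathcal C_f$. For the fixed jump, both cosine factors from Lemma~\ref{lem:mode} equal $1$, so \eqref{eq:touch} gives $|(V_\varphi(a)-V_\varphi(b))\cdot\nu|=|a-b|^p$. Hence one of $\pm V_\varphi$ is a calibration. Lower semicontinuity follows from Proposition~\ref{prop:sup}.
\end{proof}

\end{document}
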